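\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.4cm]{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator*{\osc}{osc}
\newcommand{\R}{\mathbb{R}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\inner}[2]{\langle #1,#2\rangle}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Fully nonlinear equations with anisotropic degeneracy]{$C^{1,\alpha}$-regularity for fully nonlinear elliptic equations with anisotropic degeneracy}
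\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove interior $C^{1,\alpha}$ estimates, in every dimension, for viscosity solutions of fully nonlinear equations that lose ellipticity in a direction whenever the corresponding partial derivative vanishes. No convexity, no divergence structure and no relation between the rates of degeneracy are assumed. The class contains the pseudo-Pucci equations, for which only Lipschitz continuity was known. The proof uses no Harnack inequality.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the differentiability of viscosity solutions to
\begin{align}\label{me}
\Phi(x,|Du|)\,F(x,Du,D^2u)=f(x)\quad\text{in}\quad B_1\subset\R^n,\qquad n\ge2 .
\end{align}
The scalar factor $\Phi$ may vanish or blow up at critical points. The operator $F$ is itself degenerate, in an anisotropic way. The model is
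\begin{align}\label{model}
F(x,\xi,M)=F_0\big(x,\Theta(\xi)M\Theta(\xi)\big),\qquad
\Theta(\xi)=\diag\big(|\xi_1|^{\gamma_1/2},\dots,|\xi_n|^{\gamma_n/2}\big),
\end{align}
where $\gamma_i\ge0$ and $F_0$ is uniformly elliptic; the general hypotheses are (A1)--(A4) in Section \ref{sec2}. If $\gamma_i>0$, diffusion in the direction $x_i$ stops wherever $\partial_iu=0$, however large $|Du|$ may be. The variational counterpart of \eqref{model} is the orthotropic functional
\begin{align}\label{func}
v\mapsto\sum_{i=1}^n\int_{B_1}|\partial_iv|^{p_i}\,dx,\qquad p_i=\gamma_i+2,
\end{align}
the basic example of a degenerate functional without Uhlenbeck structure. The earlier results fall into three groups.

\begin{enumerate}
\item[1.] Suppose that $F=F(D^2u)$ is uniformly elliptic. For $\Phi=t^\gamma$ with $\gamma\ge0$, Imbert and Silvestre \cite{IS} proved that solutions are $C^{1,\alpha}$, and the optimal exponent was found in \cite{ART}. Double phase factors were treated in \cite{DF}. Baasandorj, Byun, Lee and Lee \cite{BBLL} then obtained $C^{1,\alpha}$ estimates for a general class of degenerate or singular factors $\Phi(x,t)$. In these equations all directions degenerate at the same rate, so the ellipticity ratio stays bounded.

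\item[2.] For operators of type \eqref{model}, the theory has stopped at Lipschitz continuity. For equal exponents this is due to Demengel \cite{D1}, and to Birindelli and Demengel \cite{BD}, who introduced the pseudo-Pucci operators. Exponents differing by less than one were treated in \cite{D2}, and Byun and Kim \cite{BK} removed that restriction. We know of no result on continuity of the gradient for the pseudo-Pucci equations, even when $n=2$ and $f=0$.

\item[3.] Bounded local minimizers of \eqref{func} are Lipschitz continuous \cite{BBLV,BB2}. In the plane and for equal exponents they are $C^1$ \cite{BB1}, by a method originating in \cite{DS}, and the sharp H\"older exponent of the gradient has just been obtained in \cite{Ka}. Continuity of the gradient for $n\ge3$ is listed as an open problem in \cite[Remark 1.3]{BBLV} and in \cite{BBL}.
\end{enumerate}

The proofs in the first group rest on the fact that $\Phi(x,|Du|)F(D^2u)=0$ implies $F(D^2u)=0$. The Krylov--Safonov theory \cite{CC} then supplies regular functions with which to approximate $u$. There is no such reduction for \eqref{model}. For instance, $|x_1|^{1+\frac1{1+\gamma}}-|x_2|^{1+\frac1{1+\gamma}}$ solves $\sum_i|\partial_iu|^\gamma\partial_{ii}u=0$, and for $\gamma>0$ its Hessian is unbounded near points where the gradient is not zero. The homogeneous equation is thus the main difficulty. Our result is the following.

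\begin{thm}[H\"older continuity of the gradient]\label{thm:main}
Assume {\rm(A1)--(A4)} and let $u\in C(B_1)$ be a bounded viscosity solution of \eqref{me}. There is an exponent $\alpha\equiv\alpha(n,\lambda,\Lambda,\nu,s,L)\in(0,1)$ such that $u\in C^{1,\alpha}_{\rm loc}(B_1)$ and
\begin{align*}
\norm{Du}_{L^\infty(B_{1/2})}+\sup_{x\ne y\in B_{1/2}}\frac{|Du(x)-Du(y)|}{|x-y|^\alpha}\le C,
\end{align*}
where $C$ depends only on $n,\lambda,\Lambda,\nu,s,L,L_0$, $\norm{u}_{L^\infty(B_1)}$ and $\norm{f}_{L^\infty(B_1)}$.
\end{thm}

Every factor $\Phi$ allowed in \cite{BBLL} is admissible here. It may be combined with any of the following operators.
\begin{enumerate}
\item[1.] The operators \eqref{model}, with arbitrary $\gamma_i\ge0$ and any uniformly elliptic $F_0$ with H\"older continuous coefficients. This includes Pucci, Bellman and Isaacs operators. More generally, the operators of \cite{BK} are admissible.
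\item[2.] Operators that degenerate in groups of variables, such as
$|D_yu|^{\gamma_1}F_1(D^2_yu)+|D_zu|^{\gamma_2}F_2(D^2_zu)$, where $x=(y,z)$.
\item[3.] The same operators with the powers replaced by laws such as $t^p+t^q$ or $t^p\log(e+t)$, where $p,q>0$.
\item[4.] Sums of $p_k$-Laplacians, $p_k\ge2$, acting on separate groups of variables. The Euler--Lagrange operator of \eqref{func} is of this form.
\end{enumerate}

Since the theorem holds in every dimension, adding variables lets us treat equations that degenerate on any finite union of affine subspaces.

\begin{cor}\label{cor}
Let $W_1,\dots,W_d$ be subspaces that span $\R^n$, with orthogonal projections $\Pi_k$. Let $b_k\in W_k$, $\gamma_k\ge0$, and let $F_k$ be a uniformly elliptic operator on the quadratic forms of $W_k$ with $F_k(0)=0$. If $f\in C(B_1)$, then every continuous viscosity solution, in the usual sense of \cite{CIL}, of
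\begin{align*}
\sum_{k=1}^d|\Pi_kDu-b_k|^{\gamma_k}F_k\big(D^2u|_{W_k}\big)=f\quad\text{in}\quad B_1
\end{align*}
belongs to $C^{1,\alpha}_{\rm loc}(B_1)$ for some $\alpha>0$.
\end{cor}

It matters that a direction degenerates only when the derivative in that direction is critical: $|x_2|$ is a viscosity solution of $|\partial_1u|^2\Delta u=0$. We also note two limitations. Our exponent is not optimal, so for uniformly elliptic $F$ the results of \cite{ART,BBLL} are more precise. And although $\Phi$ may be singular, we do not treat negative exponents $\gamma_i$ in \eqref{model}.

The proof never differentiates the equation and uses no estimate in measure. We construct a convex function $G$ whose gradient at $\xi$ only involves directions in which $F$ is elliptic at $\xi$. A bound $G(Du)\le g$ is equivalent to a two-point inequality for $u(x)-u(y)$, and we prove a lemma of Hopf type for that inequality. It gives an alternative. Either the bound on $G(Du)$ improves in a smaller ball, or the inequality is almost an equality on a long segment passing near the center. In the second case $u$ is uniformly close to an affine function. A second two-point argument then shows that $Du$ is uniformly close to a constant, even if the equation is degenerate at that constant. These steps are iterated on ellipsoids adapted to the equation. In particular, we obtain a proof of the $C^{1,\alpha}$ estimate for $F(D^2u)=f$ that is independent of the Krylov--Safonov theorem.

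Several ingredients have earlier sources. The doubling of variables is that of Ishii and Lions \cite{IL}. Its weighted form and the use of anisotropic test functions come from \cite{BK}, and the device of discarding small components of the gradient in Section \ref{sec3} comes from \cite{D1,D2}. The alternative is modelled on the classical one for the $p$-Laplacian \cite{Ev}. That equality along a line forces a Lipschitz function to be affine was used by Crandall and Evans \cite{CE} for infinity harmonic functions.

Section \ref{sec2} contains the assumptions, the rescaling, and an inequality at maximum points on which all later arguments rely. Lipschitz continuity is proved in Section \ref{sec3} and the approximation by affine functions in Section \ref{sec4}. Theorem \ref{thm:main} and Corollary \ref{cor} are proved in Section \ref{sec5}.

\section{Preliminaries}\label{sec2}

\subsection{Notation and assumptions}
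We write $B_r(x_0)$ for an open ball, $B_r=B_r(0)$, and $\mathcal S(n)$ for the symmetric $n\times n$ matrices. The operator norm is $\norm{M}$, and $M[a]:=\inner{Ma}{a}$. We fix an orthogonal decomposition
\begin{align*}
\R^n=E_1\oplus\dots\oplus E_d,\qquad 1\le d\le n,
\end{align*}
with projections $P_k$, and put $\xi_k:=P_k\xi$.

Fix $0<\nu\le1\le s$. A nonnegative function $\varphi\in C([0,\infty))\cap C^1((0,\infty))$ is called \emph{admissible} if
\begin{align*}
\nu\varphi(t)\le t\varphi'(t)\le s\varphi(t)\quad\text{for all }t>0 .
\end{align*}
Then $\varphi(t)/t^\nu$ is nondecreasing and $\varphi(t)/t^s$ is nonincreasing. The zero function is admissible. On any Euclidean space we define $V_\varphi(\zeta):=\varphi(|\zeta|)\zeta/|\zeta|$, with $V_\varphi(0)=0$. The eigenvalues of the symmetric matrix $DV_\varphi(\zeta)$ are among $\varphi'(|\zeta|)$ and $\varphi(|\zeta|)/|\zeta|$, so
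\begin{align}\label{V1}
\nu\frac{\varphi(|\zeta|)}{|\zeta|}I\le DV_\varphi(\zeta)\le s\frac{\varphi(|\zeta|)}{|\zeta|}I .
\end{align}
If $0<\varrho:=\max\{|\zeta|,|\zeta'|\}\le R$, then
\begin{align}\label{V2}
|V_\varphi(\zeta)-V_\varphi(\zeta')|\le4s\frac{\varphi(\varrho)}{\varrho}|\zeta-\zeta'|\le8s\,\varphi(R)\Big(\frac{|\zeta-\zeta'|}{R}\Big)^{\nu}.
\end{align}
The first inequality is trivial when $|\zeta-\zeta'|\ge\varrho/2$, and follows by integrating \eqref{V1} otherwise. The second uses $\varphi(\varrho)\le(\varrho/R)^\nu\varphi(R)$.

Our hypotheses are as follows.
\begin{description}
\item[(A1)] For $k=1,\dots,d$ we are given a weight $\theta_k=\mu_k+\varphi_k$, where $\mu_k\ge0$ is a constant, $\varphi_k$ is admissible and $\theta_k(1)=1$. We set
\begin{align*}
\Theta(\xi):=\sum_k\theta_k(|\xi_k|)P_k,\qquad
\cD(\xi,\eta):=\sum_k|V_{\varphi_k}(\xi_k)-V_{\varphi_k}(\eta_k)|\,P_k .
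\end{align*}
\item[(A2)] $F:B_1\times\R^n\times\mathcal S(n)\to\R$ is continuous, $F(x,\xi,0)=0$, and for some $0<\lambda\le\Lambda$ and all $N\ge0$,
\begin{align*}
\lambda\tr\big(\Theta(\xi)N\Theta(\xi)\big)\le F(x,\xi,M+N)-F(x,\xi,M)\le\Lambda\tr\big(\Theta(\xi)N\Theta(\xi)\big).
\end{align*}
\item[(A3)] There are $L,L_0\ge0$ such that, with $\Theta=\Theta(\xi)$ and $\cD=\cD(\xi,\eta)$,
\begin{align*}
|F(x,\xi,M)-F(x,\eta,M)|&\le L\big(\norm{\cD M\Theta}+\norm{\cD M\cD}\big),\\
|F(x,\xi,M)-F(y,\xi,M)|&\le L_0|x-y|^\nu\norm{\Theta M\Theta}.
\end{align*}
\item[(A4)] $\Phi$ is continuous on $B_1\times(0,\infty)$ with $\Phi(x,t)\ge\min\{t^s,t^{-1}\}$, and $f\in C(B_1)\cap L^\infty(B_1)$.
\end{description}
A constant is \emph{universal} if it depends only on $n,\lambda,\Lambda,\nu,s,L$. The letter $c$ denotes a universal constant that may change from line to line. Our $F$ increases with $M$, which is opposite to the convention of \cite{BBLL}. The factors of that paper satisfy (A4) once the equation is multiplied by a constant.

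Let us check (A3) for the examples. We have $\Theta(\eta)=\Theta(\xi)+J\cD$, where $J$ is a multiple of the identity on each $E_k$ and $\norm J\le1$. Hence
\begin{align*}
\norm{\Theta(\eta)M\Theta(\eta)-\Theta(\xi)M\Theta(\xi)}\le2\norm{\cD M\Theta(\xi)}+\norm{\cD M\cD}.
\end{align*}
So $F_0(x,\Theta M\Theta)$ satisfies (A2) and (A3) whenever $F_0$ is uniformly elliptic, $F_0(x,0)=0$ and $|F_0(x,M)-F_0(y,M)|\le L_0|x-y|^\nu\norm M$. The same expansion applies to the terms $\theta_k(|\xi_k|)^2F_k(M|_{E_k})$ and $M[V_{\varphi_k}(\xi_k)]$, from which the other examples are built. For the operators of \cite{BK}, one changes one coordinate of $\xi$ at a time.

\begin{defn}
A function $u\in C(B_1)$ is a viscosity solution of \eqref{me} if the following holds for every $\phi\in C^2(B_1)$ and every $x\in B_1$ with $D\phi(x)\ne0$. If $u-\phi$ has a local maximum at $x$, then
\begin{align*}
\Phi(x,|D\phi(x)|)F(x,D\phi(x),D^2\phi(x))\ge f(x).
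\end{align*}
If it has a local minimum at $x$, the reverse inequality holds.
\end{defn}

Let $\bar J^{2,+}u(x)$ and $\bar J^{2,-}u(x)$ be the limiting superjets and subjets of \cite{CIL}. By (A4), a solution satisfies
\begin{align}\label{jets}
\pm F(x,\xi,X)\ge-\norm f_{L^\infty}\big(|\xi|+|\xi|^{-s}\big)\quad\text{for }(\xi,X)\in\bar J^{2,\pm}u(x),\ \xi\ne0 .
\end{align}
This is all that we use about $\Phi$ and $f$.

\subsection{Small regime}

\begin{defn}
Let $0<\delta\le1$ and let $F$ be continuous on $B_1\times\R^n\times\mathcal S(n)$. The pair $(F,u)$ is in the \emph{$\delta$-small regime} if there are weights as in (A1) and a compact convex set $\cK\subset\overline{B_1}$ such that:
\begin{description}
\item[(S1)] $u$ is Lipschitz continuous in $B_1$ and $Du\in\cK$ a.e.;
\item[(S2)] the inequalities in (A2) and (A3) hold for $\xi,\eta\in\cK$, with $L_0=\delta$;
\item[(S3)] $\pm F(x,\xi,X)\ge-\delta$ whenever $(\xi,X)\in\bar J^{2,\pm}u(x)$ and $|\xi|\ge\delta$.
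\end{description}
\end{defn}

By (S1) we have $u(x)-u(y)\le\max_{\zeta\in\cK}\inner{\zeta}{x-y}$. Hence the first component of every limiting jet of $u$ lies in $\cK$. The small regime is preserved, with the same weights and constants, when $\delta$ is increased and under the dilations
\begin{align}\label{dil}
u\mapsto r^{-1}u(rx),\qquad F\mapsto rF(rx,\xi,r^{-1}M),\qquad0<r\le1 .
\end{align}

To reach the small regime we dilate each $E_k$ by its own factor. Given $b\in\R^n$ and $\omega>0$, define $m_k=m_k(b,\omega)>0$ by
\begin{align}\label{mk}
m_k\,\theta_k(|b_k|+m_k)=\omega,\qquad\text{and put}\qquad S:=\sum_km_kP_k,\quad m_*:=\min_km_k .
\end{align}
For $\tau\ge1$ we have $\theta_k(t)\le\theta_k(\tau t)\le\tau^s\theta_k(t)$. Therefore
\begin{align}\label{mk2}
\tau^{\frac1{1+s}}m_k(b,\omega)\le m_k(b,\tau\omega)\le\tau\, m_k(b,\omega),\qquad m_k(b,\omega)\le m_k(0,\omega),\qquad m_k(0,1)=1 .
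\end{align}
We fix $c_0:=1/(4n)$ for the rest of the paper.

\begin{lem}\label{lem:scale}
Let $u$ solve \eqref{me} under {\rm(A1)--(A4)}, with $|Du|\le K$ a.e.\ in $B_{3/4}$. Let $x_0\in B_{1/2}$, $b\in\R^n$, $\omega,\rho>0$ and $0<\delta\le c_0$. Suppose that
\begin{align}\label{sc1}
\rho\le\frac{m_*}4,\qquad4L_0\Big(\frac\rho{m_*}\Big)^\nu\le\delta,\qquad\frac{\rho}{\omega^2}\norm f_{L^\infty}\big(K+(\delta m_*)^{-s}\big)\le\delta,
\end{align}
and that
\begin{align}\label{sc2}
|S^{-1}(Du-b)|\le c_0\quad\text{a.e.\ in}\quad x_0+\rho S^{-1}B_1 .
\end{align}
Then there is $b'\in\R^n$ such that
\begin{align*}
\bar u(x)&:=\rho^{-1}u(x_0+\rho S^{-1}x)-\inner{S^{-1}b'}{x},\\
\bar F(x,\xi,M)&:=\rho\,\omega^{-2}F\big(x_0+\rho S^{-1}x,\ b'+S\xi,\ \rho^{-1}SMS\big)
\end{align*}
are in the $\delta$-small regime, with the same $\nu,s$ and with $\lambda,\Lambda,L$ replaced by fixed universal constants.
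\end{lem}

\begin{proof}
Call $k$ \emph{near} if $|b_k|\le2c_0m_k$, and \emph{far} otherwise. Put $b'_k=0$ for near $k$ and $b'_k=b_k$ for far $k$. Then (S1) holds with $\cK=S^{-1}(b-b')+\overline{B_{c_0}}\subset\overline{B_1}$.

The operator $\bar F$ satisfies the inequalities of (A2) and (A3), with $L_0(\rho/m_*)^\nu$ in place of $L_0$, and with the entries of $\Theta$ and $\cD$ on $E_k$ replaced by
\begin{align*}
\hat\theta_k=\frac{\theta_k(|b'_k+m_k\xi_k|)}{\theta_k(|b_k|+m_k)},\qquad
\hat d_k=\frac{|V_{\varphi_k}(b'_k+m_k\xi_k)-V_{\varphi_k}(b'_k+m_k\eta_k)|}{\theta_k(|b_k|+m_k)} .
\end{align*}
To get (S2), it suffices to find weights $\bar\theta_k=\bar\mu_k+\bar\varphi_k$ as in (A1) such that, for $\xi,\eta\in\cK$,
\begin{align*}
c^{-1}\bar\theta_k(|\xi_k|)\le\hat\theta_k\le2\bar\theta_k(|\xi_k|),\qquad\hat d_k\le c\,|V_{\bar\varphi_k}(\xi_k)-V_{\bar\varphi_k}(\eta_k)| .
\end{align*}
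For near $k$ we take $\bar\theta_k(t)=\theta_k(m_kt)/\theta_k(m_k)$. This works because $m_k\le|b_k|+m_k\le2m_k$. For far $k$ we have $|\xi_k|\le c_0$, so that
\begin{align*}
c^{-1}(|b_k|+m_k)\le\tfrac12|b_k|\le|b_k+m_k\xi_k|\le|b_k|+m_k,
\end{align*}
and likewise for $\eta_k$. Hence $c^{-1}\le\hat\theta_k\le1$, and $\hat d_k\le c|\xi_k-\eta_k|$ by \eqref{V2}. In this case we take $\bar\theta_k(t)=(1+t)/2$.

Finally, let $\xi$ be the first component of a limiting jet of $\bar u$, with $|\xi|\ge\delta$. Then $|b'+S\xi|\le K$. Also $|b'+S\xi|\ge\delta m_*$: this is clear if $b'=0$, and otherwise $|b_k+m_k\xi_k|\ge c_0m_k$ for a far index $k$. So (S3) follows from \eqref{jets} and \eqref{sc1}.
\end{proof}

\subsection{Basic inequality at a maximum point}
We use \cite[Theorem 3.2]{CIL} in the following weighted form. It is that theorem, with parameter equal to one, written in the variables $\mathbf B^{1/2}x$; compare \cite{BK}.

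\begin{lem}[Ishii--Lions lemma]\label{lem:IL}
Let $u_1,\dots,u_j$ be continuous functions on open subsets of Euclidean spaces and let $\phi$ be $C^2$. Suppose that $\sum_iu_i(x_i)-\phi(x_1,\dots,x_j)$ has a local maximum at $\hat x$, and put $\mathbf A=D^2\phi(\hat x)$. Let $\mathbf B$ be positive definite and block diagonal, with one block for each $x_i$. Then there are $X_i$ with $(D_{x_i}\phi(\hat x),X_i)\in\bar J^{2,+}u_i(\hat x_i)$ and
\begin{align*}
-\big(1+\norm{\mathbf B^{-1/2}\mathbf A\mathbf B^{-1/2}}\big)\mathbf B\le\diag(X_1,\dots,X_j)\le\mathbf A+\mathbf A\mathbf B^{-1}\mathbf A .
\end{align*}
\end{lem}

All our test functions have the same form. Let $H(p,t)$ be a $C^2$ function on $\R^n\times(0,\infty)$, superlinear in $p$ and with $H_{pp}>0$. Let $\chi(z,t)$ be $C^2$ on the same set. We always write
\begin{align*}
h=x-y,\qquad z=\frac{x+y}2,\qquad\Psi(h,t):=\sup_{p\in\R^n}\{\inner ph-H(p,t)\},
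\end{align*}
and we consider
\begin{align}\label{W}
\cW(x,y,t):=u(x)-u(y)-\Psi(h,t)-\chi(z,t).
\end{align}
The supremum is attained at the point $p=p(h,t)$ given by $H_p(p,t)=h$. By the implicit function theorem $\Psi$ is $C^2$, with $\Psi_h=p$, $\Psi_t=-H_t$ and
\begin{align}\label{hess}
D^2\Psi[(w,\sigma)]=H_{pp}^{-1}[w-\sigma H_{pt}]-\sigma^2H_{tt},\qquad(w,\sigma)\in\R^n\times\R .
\end{align}
Here and below the derivatives of $H$ are evaluated at $(p,t)$. At a local maximum point of $\cW$, the function $u$ is touched from above at $x$ with slope $\xi$ and from below at $y$ with slope $\eta$, where
\begin{align}\label{first}
\xi=p+\tfrac12\chi_z,\qquad\eta=p-\tfrac12\chi_z;\qquad\text{moreover}\qquad H_t=\chi_t .
\end{align}

\begin{lem}\label{lem:basic}
Let $(x,y,t)$ be a local maximum point of $\cW$. Assume that the inequalities of {\rm(A2)} and {\rm(A3)} hold for the vectors $\xi,\eta$ in \eqref{first}. Let $\delta\ge0$ be such that
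\begin{align*}
F(x,\xi,X)\ge-\delta\ \text{ if }(\xi,X)\in\bar J^{2,+}u(x),\qquad F(y,\eta,Y)\le\delta\ \text{ if }(\eta,Y)\in\bar J^{2,-}u(y).
\end{align*}
Let $\beta_k,\kappa>0$ and $q\ge0$ satisfy
\begin{align*}
H_{pp}^{-1}\le\cB:=\sum_k\beta_kP_k,\qquad\chi_{zz}\le qI,\qquad\norm{\chi_{zz}}+|\chi_{zt}|\le\kappa\le\beta:=\min_k\beta_k ,
\end{align*}
and put
\begin{align*}
\theta:=\norm{\Theta(\xi)},\qquad
\cE:=\max_k\beta_k\Big(|V_{\varphi_k}(\xi_k)-V_{\varphi_k}(\eta_k)|+L_0|h|^\nu\theta_k(|\xi_k|)\Big)^2 .
\end{align*}
Then, for every $\sigma\in\R$ and every $a\in\R^n$ with $|a_k|\le\theta_k(|\xi_k|)$ for all $k$,
\begin{align}\label{basic}
\sigma^2(H_{tt}-\chi_{tt})\le c_1\Big(\cB[a-\sigma H_{pt}]+\theta^2q+(\theta^2+\sigma^2)\frac{\kappa^2}\beta+\cE+\theta\sqrt{\kappa\cE}+\delta\Big),
\end{align}
where $c_1$ is universal.
\end{lem}

\begin{proof}
\textbf{Step 1. The matrix inequality.} By \eqref{hess}, the Hessian of $\Psi+\chi$ in the variables $(x,y,t)$ is $A+Q$, where
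\begin{align*}
A[(v,v',\sigma)]=H_{pp}^{-1}[v-v'-\sigma H_{pt}],\qquad Q[(v,v',\sigma)]=D^2\chi\big[\big(\tfrac{v+v'}2,\sigma\big)\big]-\sigma^2H_{tt}.
\end{align*}
Let $\mathbf B=\diag(\cB,\cB,\beta_0)$. The $x$- and $y$-components of $Q\mathbf v$ each have length at most $\kappa|\mathbf v|/2$. So for $\beta_0$ large,
\begin{align*}
0\le A\le3\mathbf B,\qquad Q\mathbf B^{-1}Q\le\frac{\kappa^2}\beta I\le\mathbf B .
\end{align*}
It follows that $\norm{\mathbf B^{-1/2}(A+Q)\mathbf B^{-1/2}}\le4$ and $(A+Q)\mathbf B^{-1}(A+Q)\le6A+2\kappa^2\beta^{-1}I$.

Apply Lemma \ref{lem:IL} to $u(x)$, $-u(y)$ and the zero function of $t$. The second order part of a limiting superjet of the zero function is nonnegative. We thus obtain $(\xi,X)\in\bar J^{2,+}u(x)$ and $(\eta,Y)\in\bar J^{2,-}u(y)$ such that $Y\le5\cB$ and
\begin{align}\label{b1}
X[v]-Y[v']\le7\cB[v-v'-\sigma H_{pt}]+Q[(v,v',\sigma)]+\frac{2\kappa^2}\beta\big(|v|^2+|v'|^2+\sigma^2\big)
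\end{align}
for all $v,v',\sigma$. Taking $v=v'$ and $\sigma=0$ gives
\begin{align*}
N:=q'I-(X-Y)\ge0,\qquad\text{where}\quad q':=q+4\kappa^2/\beta .
\end{align*}
For $\sigma=0$, \eqref{b1} also yields $X[v]-Y[v']\le7\cB[v-v']+3\kappa(|v|^2+|v'|^2)$. With $v=0$ this shows $Y\ge-10\cB$. With $v'=v+w$ it shows
\begin{align*}
-2\inner{Yv}{w}\le N[v]+9\kappa|v|^2+18\cB[w].
\end{align*}
Replacing $w$ by its multiples, we conclude that
\begin{align}\label{b2}
\inner{Yv}{w}^2\le18\,\cB[w]\,\big(N[v]+9\kappa|v|^2\big).
\end{align}

\textbf{Step 2. Use of the equation.} Let $\Theta=\Theta(\xi)$ and $\cT=\tr(\Theta N\Theta)$. If $Z$ is either $\cD(\xi,\eta)$ or $L_0|h|^\nu\Theta$, then $\norm{Z\cB Z}\le\cE$. By \eqref{b2} and $-10\cB\le Y\le5\cB$,
\begin{align*}
\norm{ZY\Theta}^2\le18\,\cE\,(\cT+9\kappa\theta^2),\qquad\norm{ZYZ}\le10\,\cE .
\end{align*}
Since $X+N=Y+q'I$, assumption (A2) gives $F(x,\xi,X)-F(x,\xi,Y)\le n\Lambda\theta^2q'-\lambda\cT$. Together with (A3) this yields
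\begin{align*}
-2\delta\le F(x,\xi,X)-F(y,\eta,Y)\le n\Lambda\theta^2q'-\lambda\cT+c\sqrt{\cE(\cT+\kappa\theta^2)}+c\,\cE .
\end{align*}
By Young's inequality,
\begin{align}\label{b3}
\cT\le c\big(\theta^2q'+\cE+\theta\sqrt{\kappa\cE}+\delta\big).
\end{align}

\textbf{Step 3. Conclusion.} We can write $a=\Theta a'$ with $|a'|^2\le n$. Hence $N[a]\le n\cT$ and $|a|^2\le n\theta^2$. Using \eqref{b1} at the vector $(a,-a,2\sigma)$, we find
\begin{align*}
-n\cT\le(X-Y)[a]\le28\,\cB[a-\sigma H_{pt}]-4\sigma^2(H_{tt}-\chi_{tt})+c(\theta^2+\sigma^2)\frac{\kappa^2}\beta .
\end{align*}
This and \eqref{b3} prove \eqref{basic}.
\end{proof}

\section{Lipschitz continuity}\label{sec3}

For power weights, one-dimensional $E_k$ and $\Phi\equiv1$, the next lemma is due to Byun and Kim \cite{BK}. We need it for the whole class (A1)--(A4).

\begin{lem}[Lipschitz continuity]\label{lem:Lip}
Under the assumptions of Theorem \ref{thm:main}, $u$ is Lipschitz continuous in $B_{3/4}$, with a constant $K\ge1$ that has the same dependence as the constant $C$ of that theorem.
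\end{lem}

\begin{proof}
Let $T=1+\osc_{B_1}u$ and let $R\ge T$ be large. In this proof $C$ denotes constants with the stated dependence. They do not depend on $R$ until $R$ has been fixed. We write $\simeq$ for comparability up to such constants.

\textbf{Step 1. A common estimate.} Suppose that we are given functions $\omega(t)\ge R/T$ and $\vartheta(t)\in(0,1]$, and positive $C^2$ functions $\tau_k(t)$, such that for $0<t\le T$
\begin{align}\label{L1}
\tau_k\simeq\frac t{m_k^2},\qquad\tau_k'\simeq\frac1{m_k^2},\qquad\tau_k''\ge\frac{\vartheta}{Ctm_k^2},\qquad\text{where } m_k=m_k(0,\omega(t)).
\end{align}
By \eqref{mk} and \eqref{mk2}, $\theta_k(m_k)=\omega/m_k$ and $(R/T)^{1/(1+s)}\le m_k\le\omega$. For $z_0\in B_{7/8}$ we take
\begin{align*}
H=\frac12\sum_k\tau_k(t)|p_k|^2-t,\qquad\Psi=t+\sum_k\frac{|h_k|^2}{2\tau_k(t)},\qquad\chi=32^2\,T|z-z_0|^2 .
\end{align*}
Consider $\cW$ on the set where $|z-z_0|\le\frac1{32}$, $|h|\le\frac1{16}$ and $0<t\le T$, and suppose that its supremum is positive. Where $\cW>0$ we have $t<T$, $|z-z_0|<\frac1{32}$ and $|h|^2\le Ct/m_*^2$. As $u$ is locally uniformly continuous, the supremum is attained at an interior point once $R$ is large. We claim that at this point
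\begin{align}\label{L2}
\vartheta^{1+s}\le Cm_*^{-\nu}\big(|\chi_z|^2+t\big)^\nu .
\end{align}

By \eqref{first}, $\sum_k\tau_k'|p_k|^2=2$. Hence $|p_k|\le Cm_k$ for all $k$, and $|p_k|\ge m_k/C$ for some $k$. Moreover
\begin{align*}
H_{tt}\ge\frac\vartheta{Ct},\qquad|h_k|=\tau_k|p_k|\le\frac{Ct}{m_k}.
\end{align*}
Since $|\chi_z|\le C$, for large $R$ we have $|\xi_k|,|\eta_k|\le Cm_k$ and $1\le|\xi|,|\eta|\le C\omega$. By \eqref{jets}, Lemma \ref{lem:basic} applies with $\delta=C\omega$, $\beta_k=1/\tau_k$ and $q=\kappa=2\cdot32^2\,T$. Using \eqref{V2}, we have
\begin{align}\label{L3}
\theta\le\frac{C\omega}{m_*},\qquad\frac1\beta\le\frac{Ct}{m_*^2},\qquad\cE\le\frac{C\omega^2}t\Big(\frac{|\chi_z|+t}{m_*}\Big)^{2\nu}.
\end{align}

Put $\gamma=\gamma_0\sqrt\vartheta$, where $\gamma_0\in(0,1]$ is chosen below. If $|\chi_z|>\gamma m_*$, then \eqref{L2} is immediate, so assume $|\chi_z|\le\gamma m_*$. Let $\mathcal I=\{k:|p_k|\ge\gamma m_k\}$. For $k\in\mathcal I$ we have $|\xi_k|\ge\gamma m_k/2$, and so $\theta_k(|\xi_k|)\ge(\gamma/2)^s\omega/m_k$. We may therefore use
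\begin{align*}
\sigma=\frac{\gamma^s\omega}C,\qquad a=\sigma\sum_{k\in\mathcal I}\tau_k'p_k
\end{align*}
in \eqref{basic}. For this choice
\begin{align*}
\cB[a-\sigma H_{pt}]=\sigma^2\sum_{k\notin\mathcal I}\frac{(\tau_k')^2|p_k|^2}{\tau_k}\le C\gamma_0^2\,\frac{\sigma^2\vartheta}t ,
\end{align*}
with $C$ independent of $\gamma_0$. We fix $\gamma_0$ so small that this term is absorbed by the left side of \eqref{basic}. By \eqref{L3}, what remains gives
\begin{align*}
\frac{\vartheta^{1+s}\omega^2}t\le C\Big(\frac{\omega^2}{m_*^2}+\cE+\omega\Big).
\end{align*}
Since $1\le m_*\le\omega$ and $t\le T$, this proves \eqref{L2}.

\textbf{Step 2. H\"older continuity.} Take $\omega(t)=R/t$, $\vartheta=1$ and
\begin{align*}
\tau_k(t)=\int_0^t\frac{t-r}{r\,m_k(0,R/r)^2}\,dr .
\end{align*}
Then \eqref{L1} follows from \eqref{mk2}. For large $R$ the inequality \eqref{L2} is false, so $\cW\le0$. Fix such an $R$ and take $z_0=z$. Since $m_k\le R/t$, we get $u(x)-u(y)\le t+C|h|^2t^{-3}$. The choice $t=|h|^{1/2}$ gives
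\begin{align}\label{L4}
|u(x)-u(y)|\le C|h|^{1/2}\qquad\text{for }z\in B_{7/8},\ |h|\le\tfrac1{16}.
\end{align}

\textbf{Step 3. Lipschitz continuity.} Now let $z_0\in B_{3/4}$ and $\eps=\nu/(2+2s)$. With a new parameter $R$, take
\begin{align*}
\omega=R,\qquad\vartheta=(t/T)^\eps,\qquad\tau_k(t)=(t+t^{1+\eps})\,m_k(0,R)^{-2}.
\end{align*}
Again \eqref{L1} holds. At a positive maximum of $\cW$, \eqref{L4} gives $|\chi_z|^2\le C\chi\le C|h|^{1/2}\le Ct^{1/2}$. So \eqref{L2} becomes $t^{\nu/2}\le Cm_*^{-\nu}t^{\nu/2}$, which is false for large $R$. Thus $\cW\le0$. Taking $z_0=z$ and $t=|h|$ completes the proof.
\end{proof}

\section{Approximation}\label{sec4}

In this section $(F,u)$ is in the small regime, and $\theta_k=\mu_k+\varphi_k$ are the corresponding weights. At an interior maximum point of any function of the form \eqref{W} we then have $\xi,\eta\in\cK$. In particular $|\xi|,|\eta|,|p|\le1$ and $\theta\le1$.

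Define
\begin{align*}
\psi_k(t):=\mu_kt+\varphi_k(t),\qquad\Gamma_k(t):=\int_0^t\psi_k,\qquad G(\zeta):=\sum_k\Gamma_k(|\zeta_k|).
\end{align*}
Each $\psi_k$ is admissible and $\psi_k(1)=1$. The function $G$ is convex, with $DG(\zeta)=\sum_kV_{\psi_k}(\zeta_k)$. Its essential property is
\begin{align}\label{DG}
|P_kDG(\zeta)|\le\theta_k(|\zeta_k|)\qquad\text{for }|\zeta|\le1,
\end{align}
which makes $a=DG(\xi)$ an allowed direction in Lemma \ref{lem:basic}.

The Legendre transform $G^*$ has gradient $DG^*(\zeta)=\sum_kV_{\psi_k^{-1}}(\zeta_k)$. The inverse function $\psi_k^{-1}$ is admissible with exponents $1/s$ and $1/\nu$. By \eqref{V2}, on each bounded set $DG^*$ is bounded and H\"older continuous with exponent $1/s$, uniformly with respect to the weights.

The next lemma is the main step of the paper.

\begin{lem}[The alternative]\label{lem:alt}
There is a universal constant $c_2$ with the following property. For every $r\in(0,\frac14]$ there are $\eps,r_1\in(0,1)$, depending only on $r$ and universal constants, such that if $(F,u)$ is in the $\eps^2$-small regime and $G(Du)\le g$ a.e.\ in $B_1$ for a number $g$, then one of the following holds:
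\begin{enumerate}
\item[(i)] $\norm{u-l}_{L^\infty(B_r)}\le c_2r^{1+1/s}$ for some affine function $l$;
\item[(ii)] $G(Du)\le g-\eps$ a.e.\ in $B_{r_1}$.
\end{enumerate}
\end{lem}

\begin{proof}
Note that $g\ge0$, and put
\begin{align*}
\Psi_0(h,t):=tG^*(h/t)+tg=\sup_p\{\inner ph-t(G(p)-g)\}.
\end{align*}
For all $h$ and $t>0$ we have $\inner{Du}h\le\Psi_0(h,t)$ a.e. Hence
\begin{align}\label{a1}
u(x)-u(y)\le\Psi_0(x-y,t)\qquad\text{for all }x,y\in B_1,\ t>0 .
\end{align}

\textbf{Step 1. The test function.} The function $G^*$ need not be $C^2$, so we regularize $G$. For $0<\tau\le1$ let
\begin{align*}
G_\tau(p):=\sum_k\Gamma_k\big(\sqrt{|p_k|^2+\tau^2}\big).
\end{align*}
The $k$-th term is a convex $C^2$ function of $(p_k,\tau)\in E_k\times(0,\infty)$, with gradient $V_{\psi_k}(p_k,\tau)$. For $p$ in a ball of universal radius, the bound $\psi_k(\varrho)/\varrho\le c\varrho^{\nu-1}$ gives
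\begin{align}\label{a2}
0\le\partial_\tau G_\tau(p)\le c\tau^\nu,\qquad0\le G_\tau(p)-G(p)\le c\tau^{1+\nu}.
\end{align}
Let $A=\max\{12,\,2c_1/r^2\}$, with $c_1$ from \eqref{basic}, and let $0<\eps\le e^{-A}$. We use \eqref{W} with
\begin{align*}
H(p,t)&=t\big(G_{\eps t}(p)-g\big),\\
\chi(z,t)&=\eps\Big(3t-t^{1+\nu}-(e^{At}-1)\,e^{-A|z|^2/r^2}\Big).
\end{align*}
Since $G_\tau\ge G$, we have $\Psi\le\Psi_0$.

For $t\le1$ we have $e^{At}-1\le te^A$, so $\chi\ge-\eps e^At\ge-t$. Testing the supremum that defines $\Psi$ with a vector of length $2$ in the direction of $h$ gives $\Psi\ge2|h|-ct$. Since $|Du|\le1$, there is a universal $c_3\ge1$ such that
\begin{align}\label{a3}
\cW\le c_3t-|h|\qquad\text{for }0<t\le1 .
\end{align}
We fix $T=1/(2c_3)$, which is universal. From now on $|z|\le r$ and $|h|\le1$, so that $x,y\in\overline{B_{3/4}}$.

\textbf{Step 2. Almost equality implies (i).} Suppose that for some such $z$ and $h$,
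\begin{align}\label{a4}
u(x)-u(y)\ge\Psi_0(h,T)-r^2 .
\end{align}
Let $p_0=DG^*(h/T)$ and $|w|\le2r$. The H\"older continuity of $DG^*$ gives
\begin{align*}
\Psi_0\big(\tfrac h2\pm w,\tfrac T2\big)\le\tfrac12\Psi_0(h,T)\pm\inner{p_0}w+cr^{1+1/s}.
\end{align*}
On the other hand, by \eqref{a1},
\begin{align*}
u(x)-\Psi_0\big(\tfrac h2-w,\tfrac T2\big)\le u(z+w)\le u(y)+\Psi_0\big(\tfrac h2+w,\tfrac T2\big).
\end{align*}
Combining these with \eqref{a4}, we obtain
\begin{align*}
\big|u(z+w)-u(y)-\tfrac12\Psi_0(h,T)-\inner{p_0}w\big|\le r^2+cr^{1+1/s}.
\end{align*}
As $B_r\subset B_{2r}(z)$, this is (i).

In the remaining steps we assume that \eqref{a4} fails for all $|z|\le r$ and $|h|\le1$. Taking $h=0$ shows that $g\ge r^2$. We shall prove that, if $\eps$ is small,
\begin{align}\label{a5}
\cW\le0\qquad\text{for }|z|\le r,\ |h|\le1,\ 0<t\le T .
\end{align}
Below, $C$ denotes constants that depend on $r$ and universal constants, but not on $\eps$.

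\textbf{Step 3. A positive maximum is interior.} Suppose that \eqref{a5} fails. By \eqref{a3}, $\cW$ attains a positive maximum, at a point where $|h|\le c_3t\le\frac12$. There $DG^*(h/t)$ is universally bounded. Testing the supremum that defines $\Psi$ with this vector and using \eqref{a2}, we get for small $\eps$
\begin{align*}
\Psi(h,t)\ge\Psi_0(h,t)-ct(\eps t)^{1+\nu}\ge\Psi_0(h,t)-\eps t .
\end{align*}
If $|z|=r$, then $\chi\ge\eps t$, and \eqref{a1} gives $\cW\le0$. If $t=T$, the failure of \eqref{a4} gives $\cW\le-r^2+\eps+\eps e^A$, which is negative for small $\eps$. So the maximum point is interior.

\textbf{Step 4. Estimates at the maximum point.} Put $\tau=\eps t$. Directly from the formula for $\chi$,
\begin{align}\label{a6}
|\chi_z|\le C\tau,\qquad|\chi_t|\le C\eps,\qquad\norm{\chi_{zz}}+|\chi_{zt}|\le\kappa:=C\eps .
\end{align}
With $\mathsf e:=e^{At-A|z|^2/r^2}$ we also have
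\begin{align}\label{a7}
\chi_{zz}\le qI\quad\text{for }q:=\frac{2A}{r^2}\,\eps\,\mathsf e,\qquad\qquad
-\chi_{tt}\ge\eps\nu t^{\nu-1}+\eps A^2\mathsf e\ge\eps\nu t^{\nu-1}+c_1q .
\end{align}

The identity $H_t=\chi_t$ reads $G_\tau(p)+\tau\partial_\tau G_\tau(p)=g+\chi_t$. By \eqref{a2} and \eqref{a6}, it implies $n|p|\ge G(p)\ge r^2-C\eps$. Thus $|\xi|,|\eta|\ge\eps^2$ for small $\eps$, and (S3) allows us to take $\delta=\eps^2$ in Lemma \ref{lem:basic}. Recall that also $L_0=\eps^2$.

Let $\varrho_k=\sqrt{|p_k|^2+\tau^2}\in[\tau,2]$ and
\begin{align*}
\pi_k:=\frac{\psi_k(\varrho_k)}{\varrho_k}\le c\tau^{\nu-1}.
\end{align*}
By \eqref{V1} we may take $\beta_k=1/(\nu t\pi_k)$. Then
\begin{align}\label{a8}
\frac\kappa\beta\le C\eps^\nu\le1,\qquad\frac{\kappa^2}\beta\le C\eps^{1+\nu},\qquad\beta_k(\pi_k\tau)^2\le\frac{c\tau^{1+\nu}}t\le c\,\eps^{1+\nu}.
\end{align}

By \eqref{a6}, the points $(\xi_k,0)$ and $(\eta_k,0)$ of $E_k\times\R$ lie within distance $C\tau\le C\varrho_k$ of $(p_k,\tau)$. We compare each of them with $(p_k,\tau)$ by means of \eqref{V2}. Since $\varphi_k\le\psi_k$, this gives
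\begin{align}\label{a9}
|V_{\psi_k}(\xi_k,0)-V_{\psi_k}(p_k,\tau)|+|V_{\varphi_k}(\xi_k)-V_{\varphi_k}(\eta_k)|\le C\pi_k\tau .
\end{align}
Moreover $\theta_k(|\xi_k|)\le\mu_k+C\varphi_k(\varrho_k)\le C\pi_k$ and $\theta_k(|\xi_k|)\le1$, so that $\beta_k\theta_k(|\xi_k|)^2\le C/t$. Using \eqref{a8}, \eqref{a9} and $|h|\le c_3t$, we find
\begin{align}\label{a10}
\cE\le C\eps^{1+\nu}+C\eps^4t^{2\nu-1}\le C\eps^{1+\nu}t^{\nu-1}.
\end{align}

We now take $\sigma=1$ and $a=DG(\xi)$, as \eqref{DG} permits. The vector $P_kH_{pt}$ is the $E_k$-component of $V_{\psi_k}(p_k,\tau)+\tau\partial_\tau V_{\psi_k}(p_k,\tau)$. By \eqref{V1} and \eqref{a9}, it differs from $a_k$ by at most $C\pi_k\tau$. Hence, by \eqref{a8},
\begin{align}\label{a11}
\cB[a-H_{pt}]\le C\eps^{1+\nu}.
\end{align}
Finally, $H_{tt}=2\eps\,\partial_\tau G_\tau+\eps^2t\,\partial_\tau^2G_\tau\ge0$.

We insert \eqref{a6}--\eqref{a8}, \eqref{a10} and \eqref{a11} into \eqref{basic}. The term $c_1q$ cancels, and we are left with
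\begin{align*}
\eps\,\nu\,t^{\nu-1}\le C\eps^{1+\nu/2}\,t^{\nu-1}.
\end{align*}
This is false for small $\eps$, which proves \eqref{a5}.

\textbf{Step 5. Proof of (ii).} Let $r_1=r/\sqrt A$ and let $z\in B_{r_1}$ be a point at which $u$ is differentiable. Put $v=DG(Du(z))$. We use \eqref{a5} with $h=tv$, recall that $\Psi\le\Psi_0$, divide by $t$ and let $t\to0$. This gives
\begin{align*}
G(Du(z))=\inner{Du(z)}v-G^*(v)\le g+\eps\big(3-Ae^{-1}\big)\le g-\eps ,
\end{align*}
because $A\ge12$.
\end{proof}

The second lemma turns closeness of values into closeness of gradients. The equation may be degenerate at the slope of the affine function, so a perturbation argument is not available. We bound one partial derivative at a time, by a number at which the equation is elliptic in that direction.

\begin{lem}[Flatness controls the gradient]\label{lem:flat}
For every $\eps\in(0,1)$ there is $\delta_1>0$, depending only on $\eps$ and universal constants, with the following property. If $(F,u)$ is in the $\eps$-small regime and $\norm{u-l}_{L^\infty(B_1)}\le\delta_1$ for an affine function $l$, then
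\begin{align*}
|Du-Dl|\le6\sqrt n\,\eps\quad\text{a.e.\ in }B_{1/2}.
\end{align*}
\end{lem}

\begin{proof}
We take $\delta_1\le1$, so that $|Dl|\le2$. Fix $k$ and a unit vector $e\in E_k$. One of the two numbers $\inner{Dl}e+2\eps$ and $\inner{Dl}e+6\eps$ has absolute value at least $2\eps$; call it $b$. It suffices to prove
\begin{align}\label{f1}
\inner{Du}e\le b\quad\text{a.e.\ in }B_{1/2},
\end{align}
since we can then let $\pm e$ run through an orthonormal basis adapted to the decomposition.

Let $\gamma=\nu/4$ and $z_0\in B_{1/2}$. We use \eqref{W} with $\chi=|z-z_0|^2$ and
\begin{align*}
H=t(\inner pe-b)+\tfrac12t^{1+2\gamma}|p|^2+t^{1+\gamma},\qquad
\Psi=bt-t^{1+\gamma}+\frac{|h-te|^2}{2t^{1+2\gamma}},
\end{align*}
on the set where $|z-z_0|\le\frac14$, $|h|\le\frac14$ and $0<t\le T$. Here $T$ is small, depending on $\eps$, and $\delta_1:=\eps T/2$. If $\cW\le0$ on this set, then $z=z_0$ and $h=te$ give $u(z_0+\frac t2e)-u(z_0-\frac t2e)\le bt$, and \eqref{f1} follows. Suppose then that $\sup\cW>0$.

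Test the supremum that defines $\Psi$ first with a vector of length $2$ in the direction of $h$, and then with $Dl$. This gives
\begin{align*}
\cW\le ct-|h|-|z-z_0|^2,\qquad\cW\le2\delta_1-2\eps t+3t^{1+\gamma}.
\end{align*}
If $3T^\gamma\le\eps$, the second bound is nonpositive at $t=T$. So for small $T$ the function $\cW$ has an interior maximum, at which $|h|\le ct$ and $|\chi_z|\le c\sqrt t$.

The identity $H_t=0$ gives $|\inner pe-b|\le ct^\gamma$. For small $T$ we therefore have $|\xi_k|,|\eta_k|\ge\eps$. Thus (S3) applies at $x$ and at $y$, and $\theta_k(|\xi_k|)\ge\eps^s$. We use Lemma \ref{lem:basic} with
\begin{align*}
\sigma=\eps^s,\qquad a=\sigma e,\qquad\cB=t^{-1-2\gamma}I,\qquad q=\kappa=2,\qquad\delta=L_0=\eps .
\end{align*}
Here $H_{pt}=e+(1+2\gamma)t^{2\gamma}p$ and $H_{tt}\ge\gamma t^{\gamma-1}$. Hence, using \eqref{V2} for the second bound,
\begin{align*}
\cB[a-\sigma H_{pt}]\le ct^{2\gamma-1},\qquad\cE\le ct^{\nu-1-2\gamma}=ct^{2\gamma-1}.
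\end{align*}
Since $t^{2\gamma-1}\ge1$, inequality \eqref{basic} yields $\eps^{2s}\gamma\,t^{\gamma-1}\le ct^{2\gamma-1}$. This is impossible if $T$ is small.
\end{proof}

Together, the two lemmas reduce the oscillation of the gradient.

\begin{lem}\label{lem:osc}
There are universal constants $\delta\in(0,c_0]$ and $r_0\in(0,1)$ such that, if $(F,u)$ is in the $\delta$-small regime, then
\begin{align*}
|Du(x)-Du(y)|\le c_0/2\qquad\text{for a.e.\ }x,y\in B_{r_0}.
\end{align*}
\end{lem}

\begin{proof}
Let $\delta_1$ be given by Lemma \ref{lem:flat} for $\eps_0=c_0/(24\sqrt n)$. Choose $r\le\frac14$ with $c_2r^{1/s}\le\delta_1$. Let $\eps$ and $r_1$ be given by Lemma \ref{lem:alt} for this $r$, and put $\delta=\min\{\eps_0,\eps^2\}$.

By \eqref{dil}, all the functions $u_j(x)=r_1^{-j}u(r_1^jx)$ are in the $\delta$-small regime, with the same $G$. We have $G(Du_0)\le n$. As long as case (i) of Lemma \ref{lem:alt} has not occurred, case (ii) gives $G(Du_j)\le n-j\eps$ a.e.\ in $B_1$. Since $G\ge0$, case (i) holds for some $u_j$ with $j\le n/\eps$.

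The function $r^{-1}u_j(rx)$ is then within $\delta_1$ of an affine function in $B_1$. By Lemma \ref{lem:flat}, $Du$ is within $c_0/4$ of a constant vector a.e.\ in the ball of radius $rr_1^j/2$. We take $r_0=\frac12rr_1^{n/\eps}$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec5}

Let $K$ be the constant of Lemma \ref{lem:Lip}. Let $\delta$ and $r_0$ be given by Lemma \ref{lem:osc} for the structure constants produced by Lemma \ref{lem:scale}. Fix a Lebesgue point $x_0\in B_{1/2}$ of $Du$, and put $b=Du(x_0)$. For $j\ge0$ set
\begin{align*}
\omega_j:=2^{-j}\Big(\frac{3K}{c_0}\Big)^{1+s},\qquad\rho_j:=\big(2^{-2-s}r_0\big)^j\rho_0,\qquad S_j:=\sum_km_k(b,\omega_j)P_k ,
\end{align*}
where $\rho_0$ is chosen below. We claim that for every $j\ge0$
\begin{align}\label{ind}
|S_j^{-1}(Du-b)|\le c_0\quad\text{a.e.\ in}\quad x_0+\rho_jS_j^{-1}B_1 .
\end{align}

\textbf{Step 1. The initial scale.} Since $|b|\le K$, the choice of $\omega_0$ ensures that $m_k(b,\omega_0)\ge2K/c_0\ge1$. Hence we can choose $\rho_0>0$, independent of $x_0$, so that \eqref{sc1} holds for $(\omega_0,\rho_0)$. Then \eqref{ind} holds for $j=0$, because $|Du-b|\le2K$ a.e.\ in $B_{3/4}$. By \eqref{mk2},
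\begin{align}\label{half}
\tfrac12S_j\le S_{j+1}\le S_j .
\end{align}
As $\rho_{j+1}\le2^{-2-s}\rho_j$, the conditions \eqref{sc1} hold for every pair $(\omega_j,\rho_j)$.

\textbf{Step 2. Induction.} Assume \eqref{ind} for some $j$. By Lemma \ref{lem:scale}, the corresponding function $\bar u$ is in the $\delta$-small regime. The origin is a Lebesgue point of $D\bar u$, so Lemma \ref{lem:osc} gives $|D\bar u-D\bar u(0)|\le c_0/2$ a.e.\ in $B_{r_0}$. In terms of $u$, this says
\begin{align*}
|S_j^{-1}(Du-b)|\le c_0/2\quad\text{a.e.\ in}\quad x_0+r_0\rho_jS_j^{-1}B_1 .
\end{align*}
By \eqref{half}, this ellipsoid contains $x_0+\rho_{j+1}S_{j+1}^{-1}B_1$, and \eqref{ind} follows for $j+1$.

\textbf{Step 3. Conclusion.} By \eqref{mk2} we have $\norm{S_j}\le2^{-j/(1+s)}\omega_0$. Therefore \eqref{ind} implies
\begin{align*}
|Du-Du(x_0)|\le2^{-\frac j{1+s}}\,\omega_0\quad\text{a.e.\ in}\quad B_{\rho_j/\omega_0}(x_0).
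\end{align*}
Define
\begin{align*}
\alpha:=\frac{\log2}{(1+s)\log(2^{2+s}/r_0)},
\end{align*}
which is universal. Together with $|Du|\le K$, the last estimate gives $|Du(x)-Du(x_0)|\le C|x-x_0|^\alpha$ for all Lebesgue points $x,x_0\in B_{1/2}$ of $Du$. So $Du$ has a H\"older continuous representative, and $u\in C^{1,\alpha}(B_{1/2})$ with the stated bound. Translations and the dilations \eqref{dil} preserve the hypotheses, whence $u\in C^{1,\alpha}_{\rm loc}(B_1)$. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
On the Euclidean space $W_1\times\dots\times W_d$, let $\Sigma y=y_1+\dots+y_d$ and $b=(b_1,\dots,b_d)$. Put $U(y)=u(\Sigma y)-\inner by$. We claim that $U$ is a viscosity solution of
\begin{align}\label{lift}
\sum_k|D_{y_k}U|^{\gamma_k}F_k(D^2_{y_k}U)=f(\Sigma y)\quad\text{in}\quad\Sigma^{-1}(B_1).
\end{align}

Let $\phi$ touch $U$ from above at $y^0$. For $\eps>0$, let $Q$ be the second order Taylor polynomial of $\phi+\inner by+\eps|y-y^0|^2$ at $y^0$. Then $Q$ touches $u\circ\Sigma$ from above at $y^0$. Since $u\circ\Sigma$ is constant on the fibers of $\Sigma$, the restriction of $Q$ to the fiber through $y^0$ has a nondegenerate minimum at $y^0$.

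It follows that $Q_0(x):=\min\{Q(y):\Sigma y=x\}$ is a quadratic polynomial, and that the minimizer depends affinely on $x$. Hence $Q_0$ touches $u$ from above at $\Sigma y^0$, and $Q_0\circ\Sigma$ touches $Q$ from below at $y^0$. The latter gives
\begin{align*}
\Pi_kDQ_0(\Sigma y^0)-b_k=D_{y_k}\phi(y^0),\qquad D^2Q_0|_{W_k}\le D^2_{y_k}\phi(y^0)+2\eps I .
\end{align*}
Using $Q_0$ as a test function for $u$ and letting $\eps\to0$, we obtain the subsolution inequality in \eqref{lift}. The supersolution inequality is proved in the same way.

On small balls, \eqref{lift} satisfies (A1)--(A4) with $\Phi\equiv1$ and $\theta_k(t)=t^{\gamma_k/2}$. By Theorem \ref{thm:main}, $U$ is locally $C^{1,\alpha}$. Since $\Sigma$ has a linear right inverse, so is $u$.
\end{proof}

\end{document}
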